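\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\supp}{{\rm supp\:}}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\al}{\alpha}
\newcommand{\vep}{\varepsilon}

\title{Explicit distortion of $\ell_p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We give a formula for symmetric norms which arbitrarily distort $\ell_p$, $1<p<\infty$. The formula and the proof are elementary and involve no auxiliary Banach space. We then show that for any $\lambda\ge1$ Hilbert space has a $\lambda$-equivalent norm in which every infinite dimensional subspace contains almost isometric, almost 1-complemented copies of all finite dimensional spaces $\lambda$-isomorphic to a Euclidean space. An analogous result holds in $\ell_p$.
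\end{abstract}

\section{Preliminaries}

An equivalent norm $|\cdot|$ is said to $\lambda$-distort a Banach space if the supremum of $|x|/|y|$ over unit vectors $x,y$ of any infinite dimensional subspace is at least $\lambda$. By a theorem of James \cite{j} this is impossible in $c_0$ and $\ell_1$ for $\lambda>1$. Schlumprecht \cite{s} built the first space which can be $\lambda$-distorted for every $\lambda$, and Odell and Schlumprecht \cite{os} proved that $\ell_p$, $1<p<\infty$, has the same property. Their proof is indirect. A nearly biorthogonal system of asymptotic sets is carried from Schlumprecht space to $\ell_1$ with the help of an entropy maximizing map, and then to $\ell_p$ by the Mazur map. Maurey \cite{m} showed that in $\ell_2$ such sets can be made invariant under permutations of coordinates.

Pelczar \cite{p} recorded the problem of finding arbitrarily distorting norms which are defined by means of $\ell_p$ alone. She showed that the natural candidates fail: the classical and modified Tsirelson-type norms on $\ell_p$ stabilize up to a constant depending only on $p$. The lack of a proof based on the geometry of $\ell_2$ itself is also pointed out in \cite{ln,ns}, and the hope for a purely combinatorial solution of the distortion problem is expressed in \cite{brhk}.

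We solve this problem here. To each coordinate of a vector we attach a number, obtained by iterating an explicit scalar function. The one-sided maximal inequality shows that the iteration is stable under perturbation of the vector. On the other hand, in every block subspace the resulting numbers can be placed in a prescribed range by repeated averaging. This gives explicit symmetric norms with arbitrarily large distortion (Theorem \ref{main}), and an explicit H\"older function on the sphere which stabilizes on no subspace (Corollary \ref{function}). The existence of such norms and functions is due to \cite{os,m}. What is new in Section 4 is the formula and its direct verification.

The formula also locates linear combinations of rapid sequences, and we use this to strengthen the distortion theorem itself. For any $\lambda\ge 1$ we construct one norm between $\|\cdot\|_p$ and $\lambda\|\cdot\|_p$ such that \emph{every} finite dimensional norm satisfying the same two inequalities is represented, almost isometrically and almost 1-complementably, in every infinite dimensional subspace (Theorem \ref{universal}). For $p=2$ no larger class is possible, and the conclusion extends to quotients of subspaces (Corollary \ref{hilbert}).

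The closest earlier result is \cite[Theorem 3.1]{os}. It represents the monotone bases of a given length $d$ in every block subspace, by a norm which depends on $d$ and whose equivalence constant grows with $d$. All finite monotone bases at once are represented in \cite{os2}, in a space which contains no $\ell_p$. Our rapid sequences are modelled on the rapidly increasing sequences of \cite{s,gm}, and the coding in Section 5 is that of Maurey and Rosenthal \cite{mr}, as used in \cite{gm,os}.

\

We now fix the notation. Scalars are real, subspaces are closed, and $\N=\{1,2,\dots\}$. Throughout the paper
$$1<p,q<\infty,\qquad \frac1p+\frac1q=1,\qquad \kappa=\min\Big\{\frac1p,\frac1q\Big\}.$$
The unit sphere of a subspace $Y\subseteq\ell_p$ in the norm $\|\cdot\|_p$ is denoted by $S_Y$, and $\langle x,y\rangle=\sum_k x(k)y(k)$. For finitely supported vectors, $x<y$ means $\max\supp x<\min\supp y$. A block subspace is the closed span of a sequence $u_1<u_2<\dots$ of non-zero vectors. By $(x_k^*)$ we denote the non-increasing rearrangement of $(|x(k)|)$. Recall that $|\langle x,y\rangle|\le\sum_kx_k^*y_k^*$ and $\|x^*-y^*\|_p\le\|x-y\|_p$.

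For a non-negative sequence $h=(h_k)$ we write $h(E)=\sum_{k\in E}h_k$ and $h[j,i]=h_j+\dots+h_i$. Let $\Delta$ be the set of non-increasing non-negative sequences with sum 1. The \emph{profile} of a unit vector $x\in\ell_p$ is $((x_k^*)^p)_k\in\Delta$. The profile of a unit vector $y\in\ell_q$ is $((y_k^*)^q)_k$.

Finally, we use the standard perturbation argument in the following form.

\medskip\noindent (P) For any infinite dimensional subspace $Y\subseteq\ell_p$ and $0<\vep<1$ there are a block subspace $Z$ and an operator $U$ on $\ell_p$ with $\|U-I\|<\vep$ and $U(Z)\subseteq Y$.

\section{Orbits and the norms $|\cdot|_{p,n}$}

\begin{df}
For $h\in\Delta$ and $i\in\N$ put
$$W_{h,i}(z)=\sum_{k=1}^i h_k\min\{1,\sqrt{kz}\},\qquad z>0.$$
The orbit of $(h,i)$ is the sequence $z_r=z_r(h,i)\in(0,1]$ given by
$$z_0=1/i,\qquad z_{r+1}=W_{h,i}(z_r).$$
With the convention $\sup\emptyset=0$ put
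$$\zeta(h,i)=\sup\{z_r\,:\,r\ge0,\ z_r<\tfrac12h[1,i]\}.$$
\end{df}

\begin{rem}\label{basic}\rm Write $W=W_{h,i}$.
\begin{enumerate}
\item[(a)] The function $W$ is non-decreasing, so every orbit is monotone. Moreover $W\le h[1,i]$, and $W(Cz)\le\sqrt C\,W(z)$ for $C\ge1$.

\item[(b)] There are fewer than $1/\tau$ indices $k<1/\tau$. Hence for any $z,\tau>0$
$$W(z)\ge\Big(h[1,i]-\frac{h_1}\tau\Big)\min\{1,\sqrt{z/\tau}\}.$$
In particular $W(z)\ge h[1,i]-h_1/z$.

\item[(c)] By summation by parts, $W(z)$ is a linear combination of the numbers $h[j,i]$, $j\le i$, with non-negative coefficients which do not depend on $h$.

\item[(d)] For any $t>0$ we have $h(\{i:h[1,i]\le t\})\le t$.
\end{enumerate}
\end{rem}

\begin{df}
For an integer $n\ge16$ put
$$A_n=\Big\{h\in\Delta\,:\,h(\{i:n^{-10}\le\zeta(h,i)\le n^{-3}\})\ge1-\frac1n\Big\},$$
$$|x|_{p,n}=\sup_{h\in A_n}\sum_{k=1}^\infty x_k^*\,h_k^{1/q},\qquad x\in\ell_p.$$
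Given $\eta>0$, we call $h\in\Delta$ $\eta$-flat if $h_1\le\eta$ and $h(\{i:\zeta(h,i)>\eta\})\le\eta$. A unit vector is $\eta$-flat if its profile is.
\end{df}

\begin{rem}\label{norm}\rm
\begin{enumerate}
\item[(a)] The sets $A_n$ are non-empty by Lemma \ref{rapid}. Thus $|\cdot|_{p,n}$ is a supremum of Lorentz norms, and so it is a norm invariant under permutations and changes of signs.

\item[(b)] By H\"older's inequality $|x|_{p,n}\le\|x\|_p$. If $x$ is a unit vector with profile in $A_n$, then $|x|_{p,n}=1$.

\item[(c)] An $\eta$-flat sequence is $\eta'$-flat for any $\eta'\ge\eta$.
\end{enumerate}
\end{rem}

\begin{lem}\label{anflat} Every $h\in A_n$ is $1/n$-flat. \end{lem}

\proof Only $h_1\le1/n$ has to be checked. If $h_1>1/n$, the definition of $A_n$ forces $0<\zeta(h,1)\le n^{-3}$. But $W_{h,1}(z)=h_1\sqrt z$ for $z\le1$, so by induction $z_r(h,1)\ge h_1^2$ for all $r$. Hence $\zeta(h,1)\ge h_1^2>n^{-2}$, a contradiction. \qed

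\section{Almost orthogonality of the sets $A_n$}

The first lemma is the classical one-sided maximal inequality. We include its proof.

\begin{lem}\label{maximal}
Let $a,b$ be non-negative summable sequences, let $K>0$, and let $E$ be the set of those $i$ for which $a[j,i]>Kb[j,i]$ for some $j\le i$. Then $b(E)\le a(\N)/K$.
\end{lem}

\proof Take a finite set $E'\subseteq E$. Cover its largest point $i$ by an interval $[j,i]$ as above, then do the same with the largest point of $E'$ below $j$, and so on. In this way $E'$ is covered by disjoint intervals $J$ with $b(J)<a(J)/K$. \qed

The next lemma shows the role of the square root in $W_{h,i}$: errors do not accumulate along an orbit.

\begin{lem}\label{compare}
Let $a,b\in\Delta$, $i\in\N$, $K\ge1$, and assume that $K^{-1}a[j,i]\le b[j,i]\le Ka[j,i]$ for all $j\le i$. Then
$$K^{-2}z_r(a,i)\le z_r(b,i)\le K^2z_r(a,i),\qquad r\ge0.$$
\end{lem}

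\proof The two orbits start at the same point, and $W_{b,i}\le KW_{a,i}$ by Remark \ref{basic}(c). If the upper estimate holds for $r$, then by Remark \ref{basic}(a)
$$z_{r+1}(b,i)\le KW_{a,i}(K^2z_r(a,i))\le K^2z_{r+1}(a,i).$$
The lower estimate follows by exchanging $a$ and $b$. \qed

\begin{thm}\label{orth}
Let $a\in A_n$ and let $b\in\Delta$ be $n^{-13}$-flat. Then
$$\sum_ka_k^{1/p}b_k^{1/q}\le6n^{-\kappa}\qquad\mbox{and}\qquad\sum_ka_k^{1/q}b_k^{1/p}\le6n^{-\kappa}.$$
\end{thm}

\proof Let $E_a$ be the set of those $i$ for which
$$\zeta(a,i)\notin[n^{-10},n^{-3}]\quad\mbox{or}\quad b[j,i]>n\,a[j,i]\mbox{ for some }j\le i,$$
and let $E_b$ be the set of those $i$ for which
$$\zeta(b,i)>n^{-13},\quad\mbox{or}\quad b[1,i]\le2/n,\quad\mbox{or}\quad a[j,i]>n\,b[j,i]\mbox{ for some }j\le i.$$
By Lemma \ref{maximal} and Remark \ref{basic}(d) we have $a(E_a)\le2/n$ and $b(E_b)\le4/n$.

Suppose that $i\notin E_a\cup E_b$. There is $r$ with $n^{-11}<z_r(a,i)\le n^{-3}$. Lemma \ref{compare} with $K=n$ gives
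$$n^{-13}<z_r(b,i)\le 1/n<\tfrac12b[1,i].$$
Hence $\zeta(b,i)>n^{-13}$, contrary to $i\notin E_b$. Therefore $E_a\cup E_b=\N$, and by H\"older's inequality on each of these two sets
$$\sum_ka_k^{1/p}b_k^{1/q}\le a(E_a)^{1/p}+b(E_b)^{1/q}\le6n^{-\kappa}.$$
The same computation applies with $p$ and $q$ exchanged. \qed

Combining the theorem with Lemma \ref{anflat} we obtain

\begin{cor}\label{biorth}
Let $x\in\ell_p$ and $y\in\ell_q$ be unit vectors. If one of them has its profile in $A_n$ and the other in $A_m$, where $m\ge n^{13}$, then $|\langle x,y\rangle|\le6n^{-\kappa}$.
\end{cor}

\section{Distortion of $\ell_p$ by the norms $|\cdot|_{p,n}$}

Our first main result is the following.

\begin{thm}\label{main}
Let $1<p<\infty$ and $n\ge16$. For every infinite dimensional subspace $Y\subseteq\ell_p$
$$\sup_{x\in S_Y}|x|_{p,n}=1\qquad\mbox{and}\qquad\inf_{x\in S_Y}|x|_{p,n}\le6n^{-\kappa}.$$
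Consequently, for $1\le\lambda\le n^\kappa/6$ the symmetric norm
$$\max\{\|x\|_p,\ \lambda|x|_{p,n}\}$$
lies between $\|x\|_p$ and $\lambda\|x\|_p$, and on every such sphere $S_Y$ it has infimum $1$ and supremum $\lambda$.
\end{thm}

We have to find flat vectors, and vectors with profile in $A_n$, in every block subspace. This is done in Lemmas \ref{flat} and \ref{rapid}. Both rest on the following description of what happens to an orbit when a sequence $g$ is scaled and placed inside a longer sequence $h$.

\begin{lem}\label{insert}
Let $g,h\in\Delta$, $i\in\N$, $0<\al\le1$, and let $M\ge0$ be an integer such that $h_{M+k}=\al g_k$ for $1\le k\le i$. Put $G=g[1,i]$ and $H=h[1,M+i]$. Assume that $\tau,\rho>0$ satisfy
\begin{enumerate}
\item[(i)] $(M+1)\tau\le(\al G/2)^2$ and $g_1\le\tau G/2$,
\item[(ii)] the orbit of $(g,i)$ does not meet the interval $(\tau/4,\rho)$,
\item[(iii)] $4\al G<H$ and $h_1\le\al^2\rho H/4$.
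\end{enumerate}
Then $\al^2\rho/2\le\zeta(h,M+i)\le2\al G$.
\end{lem}

\proof Put $V=W_{g,i}$ and $W=W_{h,M+i}$, and let $(v_r)$ and $(z_r)$ be the corresponding orbits. Since
$$\min\{1,\sqrt{kz}\}\le\min\{1,\sqrt{(M+k)z}\}\le\min\{1,\sqrt{kz}\}+\sqrt{Mz},$$
and the first $M$ terms of $W(z)$ add up to at most $h[1,M]\sqrt{Mz}$, we have
$$\al V(z)\le W(z)\le\al V(z)+\sqrt{Mz}.$$
For $z\le\tau$, Remark \ref{basic}(b) and (i) give $\al V(z)\ge\frac12\al G\sqrt{z/\tau}\ge\sqrt{(M+1)z}$. As $\tau\le1/4$, it follows that
\begin{equation}\label{vw}
2z\le\al V(z)\le W(z)\le2\al V(z)\qquad\mbox{for }z\le\tau.
\end{equation}

From $G\le ig_1$ and (i) we get $i\ge2/\tau\ge M$. Thus $v_0/2\le z_0\le v_0\le\tau$. By (\ref{vw}) the orbit $(z_s)$ is non-decreasing and there is a least $r\ge1$ with $z_r>\tau$. We claim that
\begin{equation}\label{vz}
\tfrac12\al^2v_s\le z_s\le4v_s\qquad\mbox{for }0\le s\le r.
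\end{equation}
This is true for $s=0$. If it is true for some $s<r$, then by (\ref{vw}) and Remark \ref{basic}(a)
$$z_{s+1}\le2\al V(4v_s)\le4v_{s+1},\qquad z_{s+1}\ge\al V(\tfrac12\al^2v_s)\ge\tfrac12\al^2v_{s+1}.$$

By (\ref{vz}) we have $v_r>\tau/4$, so $v_r\ge\rho$ by (ii). Therefore
$$\al^2\rho/2\le z_r\le2\al V(z_{r-1})\le2\al G<H/2.$$
Finally, Remark \ref{basic}(b) and (iii) give $z_{r+1}\ge H-h_1/z_r\ge H/2$. Hence $\zeta(h,M+i)=z_r$. \qed

\noindent\textbf{Notation.} We say that $g\in\Delta$ has a \emph{$(\tau,\rho,\delta)$-gap} if $g_1\le\tau\delta/2$ and
$$g(\{i:g[1,i]>\delta\mbox{ and the orbit of }(g,i)\mbox{ meets }(\tau/4,\rho)\})\le\delta.$$
For finitely supported unit vectors $x_1<\dots<x_L$ in $\ell_p$ put $\mu_1=1$ and
$$\mu_j=\min\{|x_l(k)|^p\,:\,l<j,\ k\in\supp x_l\},\qquad 1<j\le L.$$

\begin{lem}\label{concat}
Let $\gamma,\delta,\rho\in(0,1]$. Let $x_1<\dots<x_L$ be unit vectors such that the profile of $x_j$ has a $(\tau_j,\rho,\delta)$-gap, where $0<\tau_j\le\gamma^3\delta^2\rho\mu_j/4$. If $\sum_j|a_j|^p=1$ and $\gamma\le|a_j|^p\le\beta$ for all $j$, then the profile $h$ of $\sum_ja_jx_j$ satisfies
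$$h(\{i:\gamma^2\rho/2\le\zeta(h,i)\le2\beta\})\ge1-2\delta-4\beta.$$
\end{lem}

\proof Let $g^j$ be the profile of $x_j$, and put $\al_j=|a_j|^p$ and $M_j=\sum_{l<j}|\supp x_l|$. Since $g^j_1\le\gamma\mu_j$, the coordinates of $a_jx_j$ do not exceed in modulus the non-zero coordinates of $a_lx_l$, $l<j$. Hence
$$h_{M_j+k}=\al_jg^j_k\qquad\mbox{for }1\le k\le|\supp x_j|.$$
Moreover $M_j\mu_j\le j-1$ and $L\le1/\gamma$, so $M_j+1\le1/(\gamma\mu_j)$.

Consider an index $M_j+i$ with $1\le i\le|\supp x_j|$, and put $G=g^j[1,i]$, $H=h[1,M_j+i]$. Discard this index if $G\le\delta$, or if the orbit of $(g^j,i)$ meets $(\tau_j/4,\rho)$, or if $H\le4\beta$. By Remark \ref{basic}(d) and the definition of a gap, the discarded indices have total mass at most $2\delta+4\beta$. For each remaining index we have
$$(M_j+1)\tau_j\le\gamma^2\delta^2/4\le(\al_jG/2)^2,\qquad g_1^j\le\tau_jG/2,$$
$$4\al_jG\le4\beta<H,\qquad h_1\le\tau_1\le\gamma^3\rho/4\le\al_j^2\rho H/4.$$
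So Lemma \ref{insert} applies and gives $\gamma^2\rho/2\le\zeta(h,M_j+i)\le2\beta$. \qed

\begin{lem}\label{flat}
For any $0<\eta<1$, every block subspace of $\ell_p$ contains a finitely supported $\eta$-flat unit vector.
\end{lem}

\proof By taking long averages, choose unit vectors $u_1<u_2<\dots$ in the subspace with $\|u_k\|_\infty\to0$. Let $g^k$ be the profile of $u_k$, and define probability measures on $[0,1]$ by
$$\nu_k(B)=g^k(\{i:\zeta(g^k,i)\in B\}).$$
Passing to a subsequence, we may assume that $(\nu_k)$ converges weakly to a measure $\nu$. Put $\delta=\eta/4$ and fix $0<\rho<\delta/2$ with $\nu((0,\rho])<\delta$.

\medskip\noindent\textbf{Claim.} \emph{For every $\tau>0$ the sequence $g^k$ has a $(\tau,\rho,\delta)$-gap for all large $k$.}

\medskip\noindent\textbf{Proof of Claim.} For large $k$ we have $g_1^k\le\tau\delta/8$. Suppose that $G=g^k[1,i]>\delta$ and that a term $v_r$ of the orbit of $(g^k,i)$ lies in $(\tau/4,\rho)$. By Remark \ref{basic}(b)
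$$v_{r+1}\ge G-4g_1^k/\tau>G/2>v_r.$$
The orbit is monotone, so $\zeta(g^k,i)=v_r$. Thus the set of such $i$ has mass at most $\nu_k([\tau/4,\rho])$. Since the interval is closed, $\limsup_k\nu_k([\tau/4,\rho])\le\nu([\tau/4,\rho])<\delta$. \qed

Take an integer $L\ge8/\eta$ and put $\gamma=\beta=1/L$. By the Claim we can select successively $x_1<\dots<x_L$ among the vectors $u_k$ so that the assumptions of Lemma \ref{concat} hold. The profile $h$ of $L^{-1/p}(x_1+\dots+x_L)$ then satisfies $h_1\le1/L$ and
$$h(\{i:\zeta(h,i)>2/L\})\le2\delta+4/L\le\eta.$$
Hence it is $\eta$-flat. \qed

\noindent\textbf{Notation.} A sequence $x_1<\dots<x_L$ of unit vectors is \emph{$n$-rapid} if $x_j$ is $n^{-20}\mu_j$-flat for each $j$. Every subsequence of an $n$-rapid sequence is $n$-rapid.

\begin{lem}\label{rapid}
Let $n\ge16$ and let $(x_j)_{j=1}^L$ be $n$-rapid. If $\sum_j|a_j|^p=1$ and $n^{-4}\le|a_j|^p\le n^{-3}/2$ for all $j$, then the profile of $\sum_ja_jx_j$ belongs to $A_n$. In particular, every block subspace contains a finitely supported unit vector with profile in $A_n$.
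\end{lem}

\proof Put
$$\gamma=n^{-4},\quad\beta=\frac{n^{-3}}2,\quad\delta=\frac1{4n},\quad\rho=\frac\delta2,\quad\tau_j=\frac{\gamma^3\delta^2\rho\mu_j}4=2^{-9}n^{-15}\mu_j.$$
Since $n\ge16$, the profile $g$ of $x_j$ is $\tau_j\delta/4$-flat. If $g[1,i]>\delta$ and the orbit of $(g,i)$ meets $(\tau_j/4,\delta/2)$, then $\zeta(g,i)>\tau_j/4$. Hence $g$ has a $(\tau_j,\rho,\delta)$-gap. The first assertion follows from Lemma \ref{concat}, because
$$\gamma^2\rho/2\ge n^{-10},\qquad2\beta=n^{-3},\qquad2\delta+4\beta\le1/n.$$
For the second, use Lemma \ref{flat} repeatedly to choose an $n$-rapid sequence of length $L=2n^3$ in the subspace, and take $a_j=L^{-1/p}$. \qed

\noindent\textbf{Proof of Theorem \ref{main}.} By Lemmas \ref{rapid} and \ref{flat}, every block subspace contains a unit vector $x$ with profile in $A_n$ and an $n^{-13}$-flat unit vector $x'$. We have $|x|_{p,n}=1$ by Remark \ref{norm}(b), and $|x'|_{p,n}\le6n^{-\kappa}$ by Theorem \ref{orth}. Since $|\cdot|_{p,n}\le\|\cdot\|_p$, property (P) transfers these estimates to an arbitrary infinite dimensional subspace, with an arbitrarily small error. \qed

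If convexity is not required, the supremum over $A_n$ can be avoided altogether. Let $\varphi_n(z)$ be the continuous function which equals 1 on $[n^{-10},n^{-3}]$, vanishes outside $[n^{-11},n^{-2}]$, and is affine in $\ln z$ on the two remaining intervals. For a unit vector $x\in\ell_p$ with profile $h$ put
$$\Phi_n(x)=\sum_{i=1}^\infty h_i\,\sup_{r\ge0}\varphi_n(z_r(h,i)).$$

\begin{cor}\label{function}
For $n\ge16$ we have $|\Phi_n(x)-\Phi_n(y)|\le9\sqrt{p\|x-y\|_p}$ for all unit vectors $x,y\in\ell_p$. For every infinite dimensional subspace $Y\subseteq\ell_p$
$$\inf_{S_Y}\Phi_n\le1/n,\qquad\sup_{S_Y}\Phi_n\ge1-1/n.$$
\end{cor}

\proof Let $a\ne b$ be the profiles of $x,y$ and put $\vep^2=\|a-b\|_1$. By H\"older's inequality $\vep^2\le2p\|x-y\|_p$, so it is enough to show that $|\Phi_n(x)-\Phi_n(y)|\le6\vep$. We may assume that $\vep\le1/2$. Apply Lemma \ref{maximal} to the sequences $|a-b|$ and $a$ with $K=\vep$. For $i$ outside a set of $a$-mass at most $\vep$, the assumption of Lemma \ref{compare} then holds with $K=(1-\vep)^{-1}$, and so
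$$|\ln z_r(a,i)-\ln z_r(b,i)|\le4\vep,\qquad r\ge0.$$
As $\varphi_n$ is a 1-Lipschitz function of $\ln z$, we get $|\Phi_n(x)-\Phi_n(y)|\le\vep^2+\vep+4\vep\le6\vep$.

If the profile $h$ of $x$ is in $A_n$, then $\Phi_n(x)\ge1-1/n$. If $h$ is $n^{-13}$-flat, then the orbit of $(h,i)$ avoids $[n^{-11},n^{-2}]$ whenever $\zeta(h,i)\le n^{-13}$ and $h[1,i]>2n^{-2}$, so $\Phi_n(x)\le n^{-13}+2n^{-2}\le1/n$. We conclude as in the proof of Theorem \ref{main}. \qed

\section{Hereditarily universal norms on $\ell_p$}

Fix $\lambda\ge1$. A norm $N$ on $\R^d$ is called \emph{admissible} if $\|\cdot\|_p\le N\le\lambda\|\cdot\|_p$. Our second main result is the following.

\begin{thm}\label{universal}
For any $1<p<\infty$ and $\lambda\ge1$ there is a norm $\tn{\cdot}$ on $\ell_p$, with $\|\cdot\|_p\le\tn{\cdot}\le\lambda\|\cdot\|_p$, which has the following property. For every infinite dimensional subspace $Y\subseteq\ell_p$, every $d\in\N$, every admissible norm $N$ on $\R^d$ and every $\vep>0$ there are operators $T:\R^d\to Y$ and $R:\ell_p\to\R^d$ such that $RT=I$ and
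$$\tn{Ta}\le(1+\vep)N(a),\qquad N(Rx)\le(1+\vep)\tn{x}\qquad(a\in\R^d,\ x\in\ell_p).$$
If $p=2$, then $R$ can be chosen to vanish on $Y^\perp$.
\end{thm}

We first define the norm. The results of Section 4 will be used both in $\ell_p$ and in $\ell_q$.

\

\noindent\textbf{Notation.} By compactness there is a sequence of admissible norms $N_s$ on $\R^{d_s}$, $s\in\N$, with the following property. For any admissible $N$ on $\R^d$ and $\vep>0$, there are infinitely many $s$ with $d_s=d$ and $(1+\vep)^{-1}N\le N_s\le(1+\vep)N$. Choose integers $n_s\ge16$ such that
\begin{equation}\label{ns}
n_{s+1}\ge n_s^{13},\qquad\lambda(4d_s/n_s)^\kappa\le1/8,
\end{equation}
and put $m_s=4n_s^3$, $L_s=d_sm_s$, $\theta_s=L_s^{-2}$.

For a finitely supported unit vector $y\in\ell_q$ put $\mu(y)=\min_{k\in\supp y}|y(k)|^q$ and $y^\sharp={\rm sign}(y)|y|^{q-1}$. Then $y^\sharp$ is a unit vector of $\ell_p$ with the same support and profile as $y$, and $\langle y^\sharp,y\rangle=1$.

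Fix $s$. Partition the finitely supported unit vectors of $\ell_q$ into countably many sets, called cells, each of diameter at most $\theta_s$ and each with $\inf\mu>0$. The set of finite sequences of cells, including the empty one, is countable. Choose an injection $\sigma_s$ of this set into $\{16^{13^l}:l\in\N\}$ whose values $k=\sigma_s(C_1,\dots,C_{j-1})$ are so large that
\begin{equation}\label{sigma}
6k^{-\kappa}\le\theta_s,\qquad\frac1k\le n_s^{-20}\inf\big(\{1\}\cup\{\mu(y):y\in C_1\cup\dots\cup C_{j-1}\}\big).
\end{equation}
A sequence ${\bf y}=(y_1<\dots<y_{L_s})$ of unit vectors of $\ell_q$ is \emph{$s$-special} if for each $j$ the profile of $y_j$ belongs to $A_{k_j}$, where $k_j$ is the value of $\sigma_s$ at the sequence of cells containing $y_1,\dots,y_{j-1}$. By Lemma \ref{anflat} and (\ref{sigma}), both $(y_j)$ in $\ell_q$ and $(y_j^\sharp)$ in $\ell_p$ are then $n_s$-rapid.

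Let $c(j)\in\{1,\dots,d_s\}$ be congruent to $j$ modulo $d_s$. For an $s$-special ${\bf y}$ and $a,f\in\R^{d_s}$ put
$$T_{\bf y}a=m_s^{-1/p}\sum_{j=1}^{L_s}a(c(j))\,y_j^\sharp,\qquad Q_{\bf y}f=m_s^{-1/q}\sum_{j=1}^{L_s}f(c(j))\,y_j,$$
and define $R_{\bf y}:\ell_p\to\R^{d_s}$ by $\langle R_{\bf y}x,f\rangle=\langle x,Q_{\bf y}f\rangle$. We have $\|T_{\bf y}a\|_p=\|a\|_p$ and $\|Q_{\bf y}f\|_q=\|f\|_q$, hence $\|R_{\bf y}x\|_p\le\|x\|_p$. Also $R_{\bf y}T_{\bf y}=I$. Finally, put
$$\tn{x}=\max\Big\{\|x\|_p,\ \sup\{N_s(R_{\bf y}x):s\in\N,\ {\bf y}\mbox{ is $s$-special}\}\Big\}.$$
This is a norm, and $\|x\|_p\le\tn{x}\le\lambda\|x\|_p$.

\begin{lem}\label{special}
If ${\bf y}$ is $s$-special, then $\tn{T_{\bf y}a}\le(1+3\lambda/m_s)N_s(a)$ for all $a\in\R^{d_s}$.
\end{lem}

\proof Assume that $\|a\|_p=1$, so that $N_s(a)\ge1$. Take an $s'$-special sequence ${\bf y}'$ and a non-zero $f\in\R^{d_{s'}}$ in the dual unit ball of $N_{s'}$. Then $\|f\|_q\le\lambda$. It is enough to prove that
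$$|\langle T_{\bf y}a,Q_{{\bf y}'}f\rangle|\le N_s(a)+3\lambda/m_s.$$

\noindent\textsc{Case $s'\ne s$.} Let $e$ be the part of the sum defining $T_{\bf y}a$ which corresponds to those $j$ for which $|a(c(j))|^p<4/n_s$. Then $\|e\|_p^p\le4d_s/n_s\le1/2$. So $T_{\bf y}a=tx+e$, where $x$ is a unit vector and $1/2\le t^p\le1$. The vector $x$ is a linear combination of an $n_s$-rapid sequence, and the $p$-th powers of the moduli of its coefficients lie between
$$\frac4{n_sm_s}=n_s^{-4}\qquad\mbox{and}\qquad\frac2{m_s}=\frac{n_s^{-3}}2.$$
By Lemma \ref{rapid} its profile belongs to $A_{n_s}$. In the same way $Q_{{\bf y}'}f/\|f\|_q=t'y+e'$, where $0<t'\le1$, the unit vector $y\in\ell_q$ has its profile in $A_{n_{s'}}$, and $\|e'\|_q^q\le4d_{s'}/n_{s'}$. By Corollary \ref{biorth} and (\ref{ns})
$$|\langle T_{\bf y}a,Q_{{\bf y}'}f\rangle|\le\lambda\big(6\min\{n_s,n_{s'}\}^{-\kappa}+\|e\|_p+\|e'\|_q\big)\le\frac68+\frac18+\frac18\le N_s(a).$$

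\noindent\textsc{Case $s'=s$.} We omit the subscript $s$. Let $(k_j)$ and $(k_j')$ be the integers attached to ${\bf y}$ and ${\bf y}'$. We have $k_1=k_1'$; let $j_0$ be the largest $j$ with $k_j=k_j'$. Since $\sigma$ is injective, $y_l$ and $y_l'$ lie in the same cell for $l<j_0$, and $k_j=k_l'$ is possible only if $j=l\le j_0$. The first fact gives
$$|\langle y_j^\sharp,y_l'\rangle-\delta_{jl}|\le\theta\qquad\mbox{if }l<j_0.$$
The second, together with Corollary \ref{biorth} and (\ref{sigma}), gives
$$|\langle y_j^\sharp,y_l'\rangle|\le\theta\qquad\mbox{if }l\ge j_0\mbox{ and }(j,l)\ne(j_0,j_0).$$
The one remaining pairing has modulus at most 1. Therefore
$$\Big|\langle T_{\bf y}a,Q_{{\bf y}'}f\rangle-\frac1m\sum_{l<j_0}a(c(l))f(c(l))\Big|\le\frac{\lambda L^2\theta+\lambda}m=\frac{2\lambda}m.$$
The sum over $l<j_0$ consists of at most $m$ complete periods, each equal to $\langle a,f\rangle$, and of an incomplete period of modulus at most $\|a\|_p\|f\|_q\le\lambda$. As $|\langle a,f\rangle|\le N_s(a)$, the required estimate follows. \qed

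\noindent\textbf{Proof of Theorem \ref{universal}.} Take a small $\vep'>0$, and choose $s$ with $d_s=d$, $3\lambda/m_s\le\vep'$ and $(1+\vep')^{-1}N\le N_s\le(1+\vep')N$. Let $Z$ and $U$ be given by (P) for $Y$ and $\vep'$. By Lemma \ref{rapid} we can choose successively unit vectors $x_1<\dots<x_{L_s}$ in $Z$ so that the vectors $y_j={\rm sign}(x_j)|x_j|^{p-1}$ form an $s$-special sequence ${\bf y}$. Then $y_j^\sharp=x_j$, so $T_{\bf y}$ takes values in $Z$. By Lemma \ref{special} and the definition of the norm
$$\tn{T_{\bf y}a}\le(1+\vep')^2N(a),\qquad N(R_{\bf y}x)\le(1+\vep')\tn{x}.$$

Put $T=UT_{\bf y}$. If $p\ne2$, put $R=R_{\bf y}U^{-1}$. If $p=2$, then $R_{\bf y}$ is the transpose $T_{\bf y}^t$ of the isometry $T_{\bf y}$, and we put $R=(T^tT)^{-1}T^t$, which vanishes on $Y^\perp$. In both cases $T$ takes values in $Y$ and $RT=I$. With respect to $\|\cdot\|_p$, the norms of $T-T_{\bf y}$ and $R-R_{\bf y}$ are bounded by a function of $\vep'$ alone which tends to 0 with $\vep'$. Both $N$ and $\tn{\cdot}$ lie between $\|\cdot\|_p$ and $\lambda\|\cdot\|_p$, so the theorem follows if $\vep'$ is small enough. \qed

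\begin{cor}\label{hilbert}
For any $\lambda\ge1$ there is a space $X$ which is $\lambda$-isomorphic to $\ell_2$ and has the following property. Let $E$ be a finite dimensional space at Banach--Mazur distance at most $\lambda$ from a Euclidean space, and let $\vep>0$. Then every infinite dimensional quotient of a subspace of $X$ contains a $(1+\vep)$-complemented subspace which is $(1+\vep)$-isomorphic to $E$.
\end{cor}

\proof Let $X=(\ell_2,\tn{\cdot})$, and write $E=(\R^d,N)$ with $N$ admissible. Given subspaces $X_2\subseteq X_1$ with $\dim X_1/X_2=\infty$, apply Theorem \ref{universal} to $Y=X_1\cap X_2^\perp$. The operator $R$ vanishes on $X_2$, so the identity of $E$ factors through $X_1/X_2$ by operators of norm arbitrarily close to 1. \qed

\begin{rem}\rm
\begin{enumerate}
\item[(a)] Every finite dimensional subspace of a quotient of $X$ is $\lambda$-isomorphic to a Euclidean space. So the class of spaces $E$ in Corollary \ref{hilbert} cannot be enlarged, and any two infinite dimensional quotients of subspaces of $X$ are finitely representable in each other.

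\item[(b)] By \cite{fkp} there are $c>0$ and, for each $d$, a $d$-dimensional space whose constant of local unconditional structure (in the sense of Gordon and Lewis) is at least $c\sqrt d$. By John's theorem this space is $\sqrt d$-isomorphic to a Euclidean space. Take $d$ to be the integer part of $\lambda^2$. Then every infinite dimensional quotient of a subspace of $X$ has constant of local unconditional structure between $c\lambda/2$ and $\lambda$.
\end{enumerate}
\end{rem}

\end{document}
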